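\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Local universality for Nikishin\\ multiple orthogonal polynomial ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the correlation kernel of a Nikishin ensemble inherits, away from the second interval, every non-degenerate scaling limit of one ordinary Christoffel--Darboux kernel. The number of generating measures and the multi-indices are arbitrary. The measures may be discrete or singular, and their supports may be unbounded or touch. We deduce that, if the first measure is determinate, the sine kernel limit and clock spacing of the zeros hold at every point where this measure has a finite positive derivative, with no condition on the other measures. Hard edges and Fisher--Hartwig singularities are treated in the same generality. For locally $C^{1,\alpha}$ varying weights, weak asymptotics of the zeros implies bulk universality.
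\end{abstract}

\section{Introduction}

Let $\sigma_1$ be a positive measure on $\R$, and let $w_1,\dots,w_p$ be positive functions such that each $w_j\sigma_1$ has finite moments. To a multi-index $\vec n\in\Z_+^p\setminus\{\vec 0\}$ we attach $N=n_1+\dots+n_p$ and the real linear space
\[
V=\operatorname{span}\{x^kw_j(x):\ 0\le k<n_j,\ 1\le j\le p\}.
\]
The \emph{multiple orthogonal polynomial} of type II is the monic polynomial $P$ of degree $N$ orthogonal to $V$ with respect to $\sigma_1$. If $\varphi_1,\dots,\varphi_N$ is a basis of $V$, the \emph{multiple orthogonal polynomial ensemble} \cite{Kui} is the probability measure
\begin{equation}\label{ensemble}
\frac1Z\det\big[x_j^{i-1}\big]\det\big[\varphi_i(x_j)\big]\,d\sigma_1(x_1)\cdots d\sigma_1(x_N).
\end{equation}
It is determinantal, and its correlation kernel with respect to $\sigma_1$ is
\[
K(x,y)=\sum_{i,j=1}^N[G^{-1}]_{j,i}\,x^{i-1}\varphi_j(y),\qquad G_{i,j}=\int x^{i-1}\varphi_j\,d\sigma_1 .
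\]
We study these objects for the following systems.

\begin{definition}\label{def}
Let $\Delta_1,\dots,\Delta_p$ be open intervals with $\Delta_j\cap\Delta_{j+1}=\emptyset$, and let $\sigma_j$ be a positive measure on $\Delta_j$ with infinite support. The \emph{Nikishin system} generated by $\sigma_1,\dots,\sigma_p$ is given by $w_1=1$ and
\[
w_j(x)=\int\!\cdots\!\int\frac{d\sigma_2(t_2)\cdots d\sigma_j(t_j)}{|x-t_2|\,|t_2-t_3|\cdots|t_{j-1}-t_j|},\qquad x\in\Delta_1,
\]
provided that all $w_j\sigma_1$ have finite moments. After a translation and a reflection we always assume that $\Delta_1\subset(0,\infty)$ and $\Delta_2\subset(-\infty,0)$.
\end{definition}

For $p=1$ the local behavior of $K$ is well understood. Lubinsky \cite{Lub} obtained the sine kernel for non-analytic weights. Eichinger, Luki\'c and Simanek \cite{ELS} derived it from a condition at a single point, and Eichinger, Luki\'c and Woracek \cite{ELW} found the necessary and sufficient condition.

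For $p\ge2$ there are general results on the weak and exterior asymptotics of $P$ \cite{GRS,Apt,ALM2} and on weak limits of $K(x,x)$ \cite{SVA}. The local results known to us require analytic weights and rest on Riemann--Hilbert analysis or explicit formulas; see \cite{KMW,LVA} and, for the related Cauchy matrix models, \cite{BGS,BB}. In particular, Aptekarev, L\'opez Lagomasino and Mart\'{\i}nez-Finkelshtein \cite{ALM1} proved the sine kernel limit for the Pollaczek system, which has $p=2$, touching unbounded intervals and a discrete $\sigma_2$. Our aim is to treat all Nikishin systems.

Put $\ell=\max_jn_j$ and $m=N-\ell$, and let $w=w_j$ for the first $j$ with $n_j=\ell$. The function $\int P(x)w(x)(x-z)^{-1}d\sigma_1(x)$ has exactly $m$ zeros outside $[0,\infty)$, all negative. Let $Q$ be the monic polynomial with these zeros. Then $P$ is the ordinary orthogonal polynomial of degree $N$ for
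\begin{equation}\label{mu}
\mu=W\sigma_1,\qquad W=w/Q .
\end{equation}
This goes back to Gonchar (see \cite{GRS,ALM2}); Proposition~\ref{prop:char} gives it in our generality. Let $k(z,z')=\sum_{j<N}p_j(z)p_j(z')$ be the Christoffel--Darboux kernel built from the orthonormal polynomials of $\mu$. The kernels $K(x,y)$ and $k(x,y)W(y)$ are different in general. Our main result compares them on small scales.

We consider a sequence of Nikishin systems and multi-indices, labelled by $n$, and write $P_n,K_n,W_n,\mu_n,k_n$ for the associated objects. The measures, the intervals, $p$ and $N$ may all depend on $n$.

\begin{theorem}\label{thm:main}
Let $\xi_n,r_n>0$ satisfy $r_n/\xi_n\to0$, and write $x_n=\xi_n+r_nx$, $y_n=\xi_n+r_ny$. Suppose that for some positive continuous functions $g_n$,
\begin{equation}\label{hyp}
\frac{d\mu_n(x_n)}{g_n(x)^2}\to d\nu(x),\qquad g_n(x)g_n(y)\,k_n(x_n,y_n)\to S(x,y),
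\end{equation}
vaguely on $\R$ and locally uniformly on $\R^2$, respectively. Suppose also that $(x-y)S(x,y)=A(x)B(y)-B(x)A(y)$, where $A,B$ are real and continuous and
\begin{equation}\label{ND}
c_1A+c_2B\notin L^2(\nu)\quad\text{for all }(c_1,c_2)\in\R^2\setminus\{(0,0)\}.
\end{equation}
Then, locally uniformly on $\R^2$,
\[
g_n(x)g_n(y)\,\frac{K_n(x_n,y_n)}{W_n(y_n)}\to S(x,y).
\]
\end{theorem}

Condition \eqref{ND} holds for the sine, Airy and Bessel kernels, among others. Thus for these kernels the universality problem with any number of weights reduces to a scalar one.

The next two theorems have no hypothesis on $k_n$ or $Q_n$. They concern
\[
\widehat K_n(x,y)=\big(W_n(x)/W_n(y)\big)^{1/2}K_n(x,y),
\]
which has the same correlation functions as $K_n$.

Let $\beta>0$ and $c_\pm\ge0$ with $c_++c_->0$, and put
\begin{equation}\label{nu}
d\nu(x)=\beta c_\pm|x|^{\beta-1}dx\qquad\text{for }\pm x>0 .
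\end{equation}
Set $\gamma=1$ if $c_+c_->0$ and $\gamma=1/2$ otherwise. Let $\mathcal B_b$ be the space of entire functions in $L^2(\nu)$ which are $O(\exp((b+\varepsilon)|z|^\gamma))$ for every $\varepsilon>0$. These are homogeneous spaces in the sense of de Branges \cite{dB}. We denote by $S_\nu(z,\overline{z'})$ the reproducing kernel of $\mathcal B_b$, with $b$ chosen so that $S_\nu(0,0)=1$. It is the sine kernel when $\nu$ is Lebesgue measure, a Bessel kernel when $c_+c_-=0$, and a confluent hypergeometric kernel in general; formulas are given in \cite{ELW}.

\begin{theorem}\label{thm:fixed}
Let $\sigma_1$ be independent of $n$ and have a determinate Hamburger moment problem. Let $h$ be a continuous increasing bijection of $(0,\infty)$, regularly varying at $0$ with index $\beta>0$. Assume that at a point $\xi>0$
\begin{equation}\label{local}
\frac{\sigma_1((\xi-r,\xi))}{h(r)}\to c_-,\qquad\frac{\sigma_1([\xi,\xi+r))}{h(r)}\to c_+\qquad(r\to0).
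\end{equation}
Let $p$, $\sigma_2,\dots,\sigma_p$ and $\vec n$ depend arbitrarily on $n$, with $N\to\infty$, and define $r_n$ by $h(r_n)K_n(\xi,\xi)=1$. Then:
\begin{enumerate}
\item[(i)] $r_n\to0$ and, locally uniformly on $\R^2$,
\[
\frac{\widehat K_n(\xi+r_nx,\xi+r_ny)}{K_n(\xi,\xi)}\to S_\nu(x,y).
\]
\item[(ii)] If $\nu$ is Lebesgue measure and $\dots<\xi_{0,n}\le\xi<\xi_{1,n}<\dots$ are the zeros of $P_n$, then $(\xi_{j+1,n}-\xi_{j,n})/r_n\to1$ for every $j\in\Z$.
\end{enumerate}
\end{theorem}

\begin{remark}
If the distribution function of $\sigma_1$ has a derivative $\sigma_1'(\xi)\in(0,\infty)$, then $1/r_n=\sigma_1'(\xi)K_n(\xi,\xi)$ and the limit is the sine kernel. So bulk universality holds almost everywhere with respect to the absolutely continuous part of $\sigma_1$. For $p=1$, Theorem~\ref{thm:fixed} is due to \cite{ELS,ELW}. It is shown in \cite{ELW} that \eqref{local} is then also necessary for a regularly varying scaling limit.
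\end{remark}

\begin{theorem}\label{thm:varying}
Let $N\to\infty$, and let $J\subset(0,\infty)$ be a compact interval on which the first measure has the density $\sigma_{1,n}'=v_ne^{-NV_n}$. Assume that the $V_n'$ are bounded in $C^\alpha(J)$ for some $\alpha\in(0,1)$, and that the $v_n$ converge in $C(J)$ to a positive function. Assume also that $N^{-1}\sum_{P_n(x)=0}\delta_x$ converges vaguely in the interior of $J$ to a measure $\lambda$.

Then $\lambda$ has a continuous density $\lambda'$ there. If $\lambda'(t)>0$, then with $x_n=t+x/(N\lambda'(t))$ and $y_n=t+y/(N\lambda'(t))$,
\[
\frac{\big(\sigma_{1,n}'(x_n)\,\sigma_{1,n}'(y_n)\big)^{1/2}}{N\lambda'(t)}\,\widehat K_n(x_n,y_n)\to\frac{\sin\pi(x-y)}{\pi(x-y)}
\]
locally uniformly on $\R^2$.
\end{theorem}

\begin{remark}
The rescaled Pollaczek system has $N=2n$ and $\sigma_{1,n}'(x)=1/\sinh(\pi n\sqrt x)$, and its zero distribution was found by Sorokin \cite{Sor}. Hence Theorem~\ref{thm:varying} contains the kernel asymptotics of \cite[Theorem~2]{ALM1}, understood up to conjugation. It combines in the same way with the weak asymptotics of \cite{GRS,ALM2}.
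\end{remark}

A common endpoint of $\Delta_1$ and $\Delta_2$ is excluded throughout; other kernels can occur at such points, cf.\ \cite{BB}. At a soft edge we prove only the reduction given by Theorem~\ref{thm:main}.

In Section~\ref{sec:mix} we write \eqref{ensemble} as a mixture of orthogonal polynomial ensembles with weights $w/q$, where $q$ is a random polynomial. In Section~\ref{sec:fluct} we bound the fluctuations of $\log(q/Q)$ by absolute constants, which is the key step. Section~\ref{sec:scalar} deals with scalar kernels, and the theorems are proved in Section~\ref{sec:asym}.

\section{Characterization as a mixture}\label{sec:mix}

Let $\Pi_j$ be the space of real polynomials of degree less than $j$, and let $\mathcal C[\eta](z)=\int(x-z)^{-1}d\eta(x)$. A $d$-dimensional space of real continuous functions on an interval is a \emph{Chebyshev space} if its nonzero elements have at most $d-1$ zeros. We use the standard fact that a continuous function with finitely many zeros changes sign at least $d$ times if it is orthogonal to such a space with respect to a positive measure with infinite support.

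A \emph{model} consists of an integer $\ell\ge0$ and the following data:
\begin{itemize}
\item a measure $\sigma$ on $(0,\infty)$ with finite moments and infinite support;
\item a finite measure $\rho$ with infinite support in a compact interval $I\subset(-\infty,0)$;
\item a Chebyshev space $\Psi$ on $I$, with basis $\psi_1,\dots,\psi_m$.
\end{itemize}
We put $N=\ell+m$ and
\begin{equation}\label{model}
\mathcal V=\Pi_\ell+\{\mathcal C[\psi\rho]:\psi\in\Psi\}.
\end{equation}
Let $\Delta(\cdot)$ be the Vandermonde determinant and $q(x)=\prod_{k=1}^m(x-y_k)$. For the natural spanning set $\varphi_1,\dots,\varphi_N$ of $\mathcal V$, the Andr\'eief and Cauchy--Vandermonde identities give
\begin{equation}\label{CV}
\det[\varphi_i(x_j)]=\pm\Delta(x)\int_{y_1<\dots<y_m}\frac{\Delta(y)\,|\det[\psi_i(y_k)]|}{q(x_1)\cdots q(x_N)}\,d\rho(y_1)\cdots d\rho(y_m).
\end{equation}
This computation is due to Coussement and Van Assche; see \cite{Kui}, where its probabilistic meaning is explained.

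By \eqref{CV}, $\mathcal V$ is a Chebyshev space of dimension $N$ on $(0,\infty)$. Moreover, the ensemble defined by $\sigma$ and $\mathcal V$ can be sampled in two steps. First draw $y_1<\dots<y_m$, and hence $q$, from the law proportional to
\begin{equation}\label{law}
D_N(\sigma/q)\,\Delta(y)\,|\det[\psi_i(y_k)]|\,d\rho(y_1)\cdots d\rho(y_m),
\end{equation}
where $D_N$ is the $N\times N$ Hankel determinant of moments. Then draw the orthogonal polynomial ensemble of $\sigma/q$. The symbols $\PP$ and $\E$ refer to the law of $q$.

By Cramer's rule and Andr\'eief's identity, the correlation kernel with respect to $\sigma$ is
\[
\mathcal K(x,x_1)=\frac NZ\int\Delta(x,x_2,\dots,x_N)\det[\varphi_i(x_j)]\,d\sigma(x_2)\cdots d\sigma(x_N).
\]
Let $k^q$ be the Christoffel--Darboux kernel of order $N$ for $\sigma/q$. Inserting \eqref{CV}, we get
\begin{equation}\label{mixture}
\mathcal K(x,y)=\E\,\frac{k^q(x,y)}{q(y)} .
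\end{equation}

For a polynomial $u$ write $\widehat u=\mathcal C[u\sigma]$. Then $u\perp\mathcal V$ with respect to $\sigma$ if and only if $u\perp\Pi_\ell$ with respect to $\sigma$ and $\widehat u\perp\Psi$ with respect to $\rho$.

\begin{lemma}\label{lem:count}
Let $u\ne0$ be a real polynomial with $u\perp\Pi_j$. Then $\widehat u$ has at most $\deg u-j$ zeros in $\C\setminus[0,\infty)$, counted with multiplicity. If also $\widehat u\perp\Psi$, then $\widehat u$ has at least $m$ zeros in $I$, and $u$ has at least $j+m$ positive zeros.
\end{lemma}

\begin{proof}
Let $R$ be a real monic polynomial of degree $d$ whose zeros are zeros of $\widehat u$. Then $R>0$ on $[0,\infty)$, and partial fractions show that $u\perp\Pi_{j+d}/R$. So $u$ changes sign at least $j+d$ times on $(0,\infty)$. If $\widehat u\perp\Psi$, then $\widehat u$ changes sign at least $m$ times on $I$, and we may take $d=m$.
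\end{proof}

Let $P$ be the monic polynomial of degree $N$ orthogonal to $\mathcal V$. By Lemma~\ref{lem:count}, $\widehat P$ has exactly $m$ zeros, all in $I$. If $Q$ is their monic polynomial, then $P\perp\Pi_N/Q$. Consequently
\begin{equation}\label{PPhat}
\frac{P(z)\widehat P(z)}{Q(z)}=\int\frac{P(x)^2}{x-z}\,\frac{d\sigma(x)}{Q(x)},\qquad\int x^\ell P\,d\sigma=\int\frac{P^2}Q\,d\sigma>0 .
\end{equation}

We call a Nikishin system \emph{separated} if $\supp\sigma_j$ is a compact subset of $\Delta_j$ for each $j\ge2$.

\begin{proposition}\label{prop:char}
Fix a Nikishin system and a multi-index.
\begin{enumerate}
\item[(i)] If the system is separated, then $V=w\mathcal V$ for a model with $\sigma=w\sigma_1$ and $\ell=\max n_j$. In particular, $K(x,y)=\mathcal K(x,y)w(y)$.
\item[(ii)] In general, $V$ is a Chebyshev space of dimension $N$ on $(0,\infty)$, and the assertions preceding \eqref{mu} hold. There are separated systems with the same $\sigma_1$ whose $P,W,k,K$ converge to the given ones, locally uniformly for positive arguments.
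\end{enumerate}
\end{proposition}

\begin{proof}
(i) We use two theorems of Fidalgo and L\'opez Lagomasino on separated systems \cite[Theorems 1.1 and 1.3, and the comment after the latter]{FL}. First, a non-trivial real combination of the $x^kw_j$, $k<n_j$, has at most $N-1$ zeros outside the convex hull of $\supp\sigma_2$. Second, $V/w$ is the corresponding space for another separated system, with the multi-index arranged in decreasing order.

Let $\rho$ be the second measure of the new system. If $m\ge1$, its support is negative, because the elements of $V/w$ are holomorphic outside the convex hull of $\supp\sigma_2$. For $k<\ell$, the quotient $(x^k-y^k)/(x-y)$ belongs to $\Pi_\ell$ as a function of $x$. Hence $V/w$ has the form \eqref{model}, where $\Psi$ is the space attached to the remaining measures and indices. It is a Chebyshev space by the first theorem.

(ii) For $j\ge2$ fix a non-degenerate compact interval $I_j\subset\Delta_j$ with $\sigma_j(I_j)>0$. Restrict $\sigma_j$ to compact intervals exhausting $\Delta_j$ as $\varepsilon\to0$, and add $\varepsilon\,dx|_{I_j}$. This gives separated systems, which we mark with a superscript $\varepsilon$. Since $|t-s|\le C|t'-s|$ for $t,t'\in I_j$ and $s\notin\Delta_j$, we have $w_j^\varepsilon\le Cw_j$ on $(0,\infty)$. Also $w_j^\varepsilon\to w_j$ locally uniformly in $\C\setminus(-\infty,0]$. By Hurwitz's theorem, an element of $V$ either vanishes identically or has at most $N-1$ zeros there.

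The $w_j$ are linearly independent over the polynomials. Indeed, suppose that $\sum a_jw_j\equiv0$. Stieltjes inversion shows that $\sum_{j\ge2}a_j\widetilde w_j=0$ almost everywhere with respect to $\sigma_2$, where the $\widetilde w_j$ are the weights generated by $\sigma_2,\dots,\sigma_p$. This form has infinitely many zeros in $\Delta_2$, so it vanishes identically, and induction on $p$ applies. Thus $V$ is a Chebyshev space of dimension $N$. It follows that $Z\ne0$, that $P$ has $N$ simple positive zeros, and that $P^\varepsilon\to P$ and $K^\varepsilon\to K$.

We claim that the zeros of $Q^\varepsilon$ stay in a compact subset of $(-\infty,0)$. For such a zero $y_\varepsilon$,
\[
\int\frac{x^iP^\varepsilon w^\varepsilon}{x-y_\varepsilon}\,d\sigma_1=0,\qquad i=0,\dots,\ell .
\]
If $y_\varepsilon\to-\infty$ along a sequence, the case $i=\ell$ gives $P\perp x^\ell w$. If $y_\varepsilon\to0$, we take $i=0$. As $P(0)\ne0$, Fatou's lemma shows that $w/x$ is integrable, and dominated convergence gives $P\perp w/x$.

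The spaces obtained by adjoining $x^\ell w^\varepsilon$ or $w^\varepsilon/x$ to $V^\varepsilon$ are Chebyshev spaces of dimension $N+1$. This follows from \eqref{CV}, with an additional variable $y_{m+1}=0$ in the second case. Choose in the relevant space an element $v^\varepsilon$ with $Pv^\varepsilon\ge0$ and with a coefficient vector of length one. A limit $v$ satisfies $Pv\ge0$. It has finitely many zeros, since $xv$ is a non-trivial polynomial combination of the $w_j$. This contradicts $\int Pv\,d\sigma_1=0$ and proves the claim.

Any limit $Q$ of $Q^\varepsilon$ therefore has $m$ negative zeros and satisfies $P\perp w\Pi_N/Q$. By the first part of Lemma~\ref{lem:count}, these are all the zeros of $\mathcal C[Pw\sigma_1]$. Hence $Q^\varepsilon\to Q$, and $k^\varepsilon\to k$ by dominated convergence.
\end{proof}

\section{Fluctuations of the random poles}\label{sec:fluct}

In this section we fix a model with $\ell\ge1$ and study the random function
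\[
F=\log(q/Q).
\]
The letter $C$ denotes absolute constants. We may assume that $m\ge1$.

\begin{lemma}\label{lem:bloch}
Let $f$ be holomorphic and zero-free in the upper half-plane $\C_+$, and let it take each real value at most once. Then $|f'(z)/f(z)|\le C/\Im z$.
\end{lemma}

\begin{proof}
The image of $\log f$ contains no disk of radius greater than $2\pi$. Such a disk would contain points $c+\pi ij$ and $c+\pi i(j+2)$ with $c\in\R$ and $j\in\Z$. Now apply Bloch's theorem to $\log f$ in the disk with center $z$ and radius $\Im z$.
\end{proof}

\begin{proposition}\label{prop:moment}
For every $t>0$ we have $\E\,e^{F(x)-F(t)}=e^{G_t(x)}$, where
\[
G_t(t)=0,\qquad|G_t'(x)|\le C/x,\qquad|G_t''(x)|\le C/x^2\qquad(x>0).
\]
In particular,
\begin{equation}\label{expmoment}
\E\,e^{F(x)-F(t)}\le e^{C|\log(x/t)|},\qquad x,t>0.
\end{equation}
\end{proposition}

\begin{proof}
Put $T(z)=\E[q(z)/q(t)]$. We shall factor $T/Q$ into functions covered by Lemma~\ref{lem:bloch}. Let $d\rho_t(y)=d\rho(y)/(t-y)$. Let $R$ be the type II polynomial of the model in which $\rho$ is replaced by $\rho_t$. Let $U$ be that of the model in which, in addition, $\ell$ is replaced by $\ell-1$. Their degrees are $N$ and $N-1$.

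\emph{Step 1: $T$ is a nonzero multiple of $R\widehat U-U\widehat R$.}
Let $\pi_j$ be the monic orthogonal polynomials of $\sigma$. Up to sign, the total mass of \eqref{law} is the determinant of the pairing between $\pi_0,\dots,\pi_{N-1}$ and the basis of $\mathcal V$. This matrix is block triangular. Replacing $\rho$ by $(z-y)\rho_t$, we find
\[
T(z)=\mathrm{const}\cdot\det\Big[\int(y-z)\,\widehat\pi_j(y)\,\psi_i(y)\,d\rho_t(y)\Big]_{1\le i\le m,\ \ell\le j<N}.
\]
On the span of $\pi_{\ell-1},\dots,\pi_N$ consider the determinant of the $m+2$ functionals
\[
u\mapsto u(z),\qquad u\mapsto\widehat u(z),\qquad u\mapsto\int\widehat u\,\psi_i\,d\rho_t\quad(1\le i\le m).
\]
The last $m$ of them annihilate $R$ and $U$, so the determinant is a constant multiple of $(R\widehat U-U\widehat R)(z)$.

We evaluate it again in the basis formed by $\pi_{\ell-1}$, $\pi_\ell$ and $(x-z)\pi_j$, $\ell\le j<N$. The passage to this basis is unitriangular. Since $j\ge1$, the transform of $(x-z)\pi_j$ is $(y-z)\widehat\pi_j(y)$. So the first two functionals annihilate the last $m$ vectors. By the Christoffel--Darboux formula, $\pi_{\ell-1}\widehat\pi_\ell-\pi_\ell\widehat\pi_{\ell-1}$ is a nonzero constant. Hence the determinant is a nonzero multiple of $T(z)$.

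\emph{Step 2: $H=\widehat U/\widehat R-U/R$ maps $\C_+$ into $\C_+$.}
Let $c$ be real. By Lemma~\ref{lem:count} with $j=\ell-1$, the polynomial $U-cR$ has at least $N-1$ real zeros. Its transform has at least $m$ real zeros and at most $m+1$ in all. Non-real zeros come in pairs, so neither function has any. Thus $\Im(U/R)$ and $\Im(\widehat U/\widehat R)$ have constant signs in $\C_+$.

As $z\to i\infty$ we have $U/R\sim1/z$. By the second formula in \eqref{PPhat}, applied to $R$ and to $U$, we also have $\widehat U/\widehat R\sim c_0z$ with $c_0>0$. This determines both signs.

\emph{Step 3: comparison of $R$ with $P$.}
For real $c$ put $u=(t-x)P-cR$. Then $\deg u=N+1$ and $u\perp\Pi_{\ell-1}$. Moreover, $\widehat u=(t-y)\widehat P-c\widehat R$ is orthogonal to $\Psi$ with respect to $\rho_t$. By Lemma~\ref{lem:count}, $u$ has at least $N-1$ real zeros, and $\widehat u$ has at least $m$ real zeros out of at most $m+2$. So each has at most one zero in $\C_+$. Therefore the functions
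\[
f_1=(t-z)P/R,\qquad f_2=(t-z)\widehat P/\widehat R,
\]
which are holomorphic and zero-free in $\C_+$, take each real value at most once.

\emph{Step 4.} By Step 1,
\[
\frac TQ=\mathrm{const}\cdot\frac{P\widehat P}Q\cdot H\cdot\frac{(t-z)^2}{f_1f_2}.
\]
The function $P\widehat P/Q$ maps $\C_+$ into $\C_+$ by \eqref{PPhat}. So Lemma~\ref{lem:bloch} applies to it, and also to $H$, $t-z$, $f_1$ and $f_2$. Since $T>0$ on $(0,\infty)$, the function $G_t=\log(Q(t)T/Q)$ is holomorphic in $\C\setminus(-\infty,0]$, and $|G_t'(z)|\le C/|\Im z|$.

On the circle $|z-x|=x/2$ we have $|(z-x)^2-x^2/4|=x|\Im z|$. The maximum principle for $((z-x)^2-x^2/4)G_t'(z)$ gives $|G_t'(z)|\le C/x$ for $|z-x|\le x/4$. Cauchy's estimate then bounds $G_t''$.
\end{proof}

For $\xi>0$ define the seminorm
\[
\|f\|_\xi=\sup_{x>0,\ x\ne\xi}\frac{|f(x)-f(\xi)|}{d^{1/2}+d},\qquad d=|\log(x/\xi)| .
\]

\begin{proposition}\label{prop:tight}
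For all $\xi>0$ and $M>0$ we have $\PP(\|F\|_\xi>M)\le C/M^2$.
\end{proposition}

\begin{proof}
Differentiating the identity of Proposition~\ref{prop:moment} in $x$ at $x=t$ gives
\[
|\E F'(t)|\le C/t,\qquad\big|\E[F''(t)+F'(t)^2]\big|\le C/t^2 .
\]
Put $t_j=e^j\xi$ and $X_j^2=t_j\int_{t_j}^{t_{j+1}}F'(t)^2dt$ for $j\in\Z$. Integrating the second bound and using the first at the endpoints, we get $\E X_j^2\le C$.

Let $M$ be large. By Markov's inequality and \eqref{expmoment}, outside an event of probability at most
\[
\sum_j\frac C{M^2(1+|j|)^2}+2\sum_{j\ne0}e^{(C-M)|j|}\le\frac{C'}{M^2}
\]
we have $X_j\le M(1+|j|)$ and $|F(t_j)-F(\xi)|\le M|j|$ for all $j$. By the Cauchy--Schwarz inequality, $|F(x)-F(x')|\le CX_j|\log(x/x')|^{1/2}$ on $[t_j,t_{j+1}]$. Hence $\|F\|_\xi\le CM$ outside that event.
\end{proof}

\section{Local analysis of scalar kernels}\label{sec:scalar}

\subsection{Stability of scaling limits}

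We first show that perturbations of the size found in Proposition~\ref{prop:tight} do not affect a non-degenerate limit. The last step of the proof is Lubinsky's comparison argument \cite{Lub}. A related observation on Christoffel transforms appears in \cite{NNS}.

\begin{lemma}\label{lem:stable}
Let $\mu_n$ be measures on $(0,\infty)$ with finite moments of all integer orders. Suppose that $r_n/\xi_n\to0$ and that \eqref{hyp} and \eqref{ND} hold. If $f_n(\xi_n)=0$ and $\sup_n\|f_n\|_{\xi_n}<\infty$, then \eqref{hyp} holds for $e^{f_n}\mu_n$, with the same $g_n$, $\nu$ and $S$.
\end{lemma}

\begin{proof}
Let $\mathcal P_n$ be the span of the orthonormal polynomials $p_{N-1},p_N$ of $\mu_n$. Let $L$ be one of the functions $1$, $x/\xi_n$, $(x+\xi_n)/(2\xi_n)$, so that $L(x_n)\to1$ locally uniformly. We claim:
\begin{equation}\label{vanish}
u_n\in\mathcal P_n,\ \ \|u_n/L\|_{L^2(\mu_n)}=1\quad\Longrightarrow\quad g_n(x)u_n(x_n)\to0\ \text{ locally uniformly.}
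\end{equation}
Choose $a,b$ with $A(a)B(b)\ne B(a)A(b)$. The polynomials $(x-a)g_n(a)k_n(x_n,a_n)$ and $(x-b)g_n(b)k_n(x_n,b_n)$ in the variable $x_n$ lie in $\mathcal P_n$. After multiplication by $g_n(x)$ they converge to a basis of $\operatorname{span}\{A,B\}$, so they form a basis of $\mathcal P_n$ for large $n$. Suppose that the coefficients of $u_n$ in this basis do not tend to zero. Normalize them and pass to a subsequence. By the vague convergence in \eqref{hyp}, we obtain a non-trivial combination of $A$ and $B$ in $L^2(\nu)$. This contradicts \eqref{ND} and proves \eqref{vanish}.

Each of the following operations changes a subspace of $L^2(\mu_n)$ by one unit vector as in \eqref{vanish}, and therefore preserves \eqref{hyp}.
\begin{itemize}
\item Replace $N$ by $N\pm1$. The vector is $p_N$ or $p_{N-1}$. (Since $S\not\equiv0$, this shows that $N\to\infty$.)
\item Replace $(\mu_n,N)$ by $(L^2\mu_n,N-1)$, where $L\ne1$. The orthogonal complement of $L\Pi_{N-1}$ in $\Pi_N$ is spanned by $k_n(\cdot,z_0)$, where $L(z_0)=0$, and $Lk_n(\cdot,z_0)\in\mathcal P_n$.
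\item Replace $(\mu_n,N)$ by $(L^{-2}\mu_n,N+1)$, where $L\ne1$. If $u/L\in\Pi_{N+1}/L$ is orthogonal to $\Pi_N\supset L\Pi_{N-1}$, then $u\perp\Pi_{N-1}$, so $u\in\mathcal P_n$.
\end{itemize}
As the limit is unchanged, these operations can be iterated. So for each fixed $j$, \eqref{hyp} holds for the kernels $k_n^\pm$ of order $N$ of the measures $\theta^{\pm1}\mu_n$, where
\[
\theta(x)=\Big(\frac{(x+\xi_n)^2}{4x\xi_n}\Big)^{2j}=\cosh^{4j}(d/2),\qquad d=|\log(x/\xi_n)| .
\]

Given $\varepsilon>0$, choose $j$ so that $|f_n|\le\varepsilon+\log\theta$ for all $n$. Let $k_n^*$ be the kernel of $e^{f_n}\mu_n$. Reproducing kernels decrease as the measure increases, so $e^{-\varepsilon}k_n^+\le k_n^*\le e^\varepsilon k_n^-$ in the sense of positive semidefinite kernels. Thus $k_n^*-e^{-\varepsilon}k_n^+$ is positive semidefinite, and after rescaling its diagonal is $O(\varepsilon)+o(1)$ on compact sets. By the Cauchy--Schwarz inequality the same holds off the diagonal. Finally, $f_n(x_n)\to0$ locally uniformly, which gives the convergence of the measures.
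\end{proof}

\subsection{Identification of the limit}

Let $\nu$ be given by \eqref{nu}, and put $S_\nu^a(z,z')=a^\beta S_\nu(az,az')$ for $a\ge0$. By homogeneity, the $S_\nu^a$ with $a>0$ are the kernels of the spaces $\mathcal B_b$. The use of de Branges spaces in universality problems goes back to \cite{Lub2,ELS,ELW}. We need two classical theorems.
\begin{itemize}
\item \emph{Krein's theorem} \cite[Chapter 6]{RR}. An entire function $f$ of bounded type in both half-planes has exponential type, equal to the larger of the two numbers $\limsup_{y\to+\infty}y^{-1}\log|f(\pm iy)|$.
\item \emph{The ordering theorem} \cite[Theorem 35]{dB}. Let the de Branges spaces $\mathcal H(E_1)$, $\mathcal H(E_2)$ be contained isometrically in one space $L^2(\nu)$. If $E_1/E_2$ is of bounded type in $\C_+$ and has no real zeros or poles, then one of the spaces contains the other.
\end{itemize}

The kernel $S_\nu$ satisfies \eqref{ND}. Indeed, a combination of $A$ and $B$ in $L^2(\nu)$ belongs to $\mathcal B_b$, and so is orthogonal to the domain of multiplication by $z$ in $\mathcal B_b$ \cite[Theorem 29]{dB}. This domain is dense. To see this, approximate $f$ by $f(\vartheta z)$ with $\vartheta<1$, and multiply by $\sin(\varepsilon z)/(\varepsilon z)$ if $\gamma=1$, or by $\sin^2(\varepsilon\sqrt{\pm z})/(\pm\varepsilon^2z)$ if $\gamma=1/2$ and $c_\pm>0$.

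\begin{lemma}\label{lem:ident}
Let $k_n$ be Christoffel--Darboux kernels of measures $\mu_n$ on $\R$. Let $g_n$ be holomorphic and zero-free in disks exhausting $\C$, and positive on the real axis. Suppose that $g_n^{-2}\mu_n\to\nu$ vaguely and that $g_n(z)g_n(z')k_n(z,z')\to S(z,z')$ locally uniformly in $\C^2$. If $S(\cdot,t)$ is of bounded type in $\C_+$ for every real $t$, then $S=S_\nu^a$ for some $a\ge0$.
\end{lemma}

\begin{proof}
Assume that $S\not\equiv0$. Passing to the limit on compact sets, we see that $S(z,\cdot)\in L^2(\nu)$ and that $S$ is the kernel of a self-adjoint contraction $\mathsf S$ on $L^2(\nu)$. Fix a real $t$ with $f=S(\cdot,t)\not\equiv0$, and put $f_n=g_n(t)k_n(\cdot,t)$. The polynomials $f_n$ have only real zeros, and hence so does $f$.

\emph{Claim. Let $\Phi\in L^2(\nu)$ be entire and of bounded type in both half-planes. If $\Phi(iy)/f(iy)\to0$ as $y\to\pm\infty$, then $\mathsf S\Phi=\Phi$.}

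Take a real $\phi\in C_c(\R)$, and let $u_n$ be the component of $\phi/g_n$ orthogonal to $\Pi_N$ in $L^2(\mu_n)$. The norms of $u_n$ and $f_n$ are bounded, and $g_nu_n\to u=\phi-\mathsf S\phi$ locally uniformly. By orthogonality,
\[
f_n\,\mathcal C[u_n\mu_n]=\mathcal C[f_nu_n\mu_n].
\]
The right side is uniformly $O(1/|\Im z|)$ and tends to $\Gamma=\mathcal C[fu\nu]$.

We show that $D=\Phi\Gamma/f-\mathcal C[\Phi u\nu]$ is entire. Let $f(\pm R)\ne0$, and let $\chi\in C_c(\R)$ equal $1$ near $[-R,R]$. The functions
\[
D_n=\frac\Phi{g_n}\,\mathcal C[u_n\mu_n]-\mathcal C\Big[\chi\frac\Phi{g_n}u_n\mu_n\Big]
\]
are holomorphic near the disk $|z|\le R$, because the singular parts combine into a difference quotient of $\Phi/g_n$. On $|z|=R$ they are uniformly $O(1/|\Im z|)$. Hence $(z^2-R^2)D_n$ is uniformly bounded in the disk. The limit $D+\mathcal C[(1-\chi)\Phi u\nu]$ is therefore holomorphic in $|z|<R$, and so is $D$.

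Now $D$ is of bounded type in both half-planes, and $D(iy)\to0$ as $y\to\pm\infty$. By Krein's theorem it has zero exponential type, and the Phragm\'en--Lindel\"of principle gives $D\equiv0$. Multiplying $D(iy)=0$ by $y$ and letting $y\to\infty$, we obtain $\int\Phi(\phi-\mathsf S\phi)\,d\nu=0$. This proves the claim.

The function $f$ has infinitely many zeros $t_j$. Otherwise it would be a polynomial times $e^{cz}$ with $c$ real. Bounded type would force $c=0$, which is impossible for $f\in L^2(\nu)$. Hadamard's factorization gives
\[
|f(iy)|^2=\mathrm{const}\cdot y^{2d}\prod_{t_j\ne0}(1+y^2/t_j^2).
\]
So the claim applies to $\Phi(z)=f(\vartheta z)$ for $0<\vartheta<1$. Letting $\vartheta\to1$, we get $\mathsf Sf=f$, that is,
\[
\int S(s,x)S(x,t)\,d\nu(x)=S(s,t),\qquad s,t\in\R .
\]
Thus the Hilbert space $\mathcal H$ with reproducing kernel $S(z,\overline{z'})$ is contained isometrically in $L^2(\nu)$.

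Next, $S(x_0,x_0)>0$ for real $x_0$. Otherwise $S(x_0,\cdot)\equiv0$, and $f$ has a zero of some order $d\ge1$ at $x_0$. The claim for $\Phi=f/(z-x_0)^d$ then gives $\Phi(x_0)=0$, a contradiction.

The kernel $\Omega(z,z')=(z-z')S(z,z')$ inherits from the Christoffel--Darboux formula the identity
\[
\Omega(z,z')\Omega(s,t)=\Omega(z,s)\Omega(z',t)-\Omega(z,t)\Omega(z',s).
\]
Choose real $s,t$ with $\Omega(s,t)\ne0$. This gives $\pi\Omega(z,z')=B(z)A(z')-A(z)B(z')$, with $A,B$ real entire functions of bounded type. The function $E=A-iB$ has no real zeros, and $|E(z)|^2-|E(\bar z)|^2=4\pi\,\Im z\,S(z,\bar z)>0$ in $\C_+$. Hence $\mathcal H=\mathcal H(E)$.

By the ordering theorem, $\mathcal H$ is comparable with every $\mathcal B_b$. Therefore $S(z,\bar z)\ge S_\nu^a(z,\bar z)$ for all $z$ when $a^\beta<S(0,0)$, and the reverse inequality holds when $a^\beta>S(0,0)$. By continuity in $a$ and polarization, $S=S_\nu^a$ with $a^\beta=S(0,0)$.
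\end{proof}

\subsection{A fixed first measure}

The next statement extends the sufficient condition of \cite{ELS,ELW} to orthogonal rational functions with arbitrary negative poles. For regular measures on an interval, such kernels were studied in \cite{DL}.

\begin{proposition}\label{prop:fixed}
Under the hypotheses of Theorem~\ref{thm:fixed}, every subsequence has a further subsequence and scales $s_n\to0$ such that, with $z_n=\xi+s_nz$ and $z_n'=\xi+s_nz'$,
\[
h(s_n)\,W_n(z_n)^{1/2}W_n(z_n')^{1/2}\,k_n(z_n,z_n')\to S_\nu(z,z')
\]
locally uniformly in $\C^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the varying factor.}
Let $0>y_1\ge y_2\ge\dots\ge y_m$ be the zeros of $Q_n$. Put
\[
T_n(x)=x\prod_{j\text{ odd}}(x-y_j),\qquad\omega_n=\frac{T_n^2W_n}{(T_n^2W_n)(\xi)} .
\]
Then $\deg T_n\le N/2+1$. The function $w$ is either $1$ or of the form $\int(x-y)^{-1}d\eta(y)$, with $\eta\ge0$ on $(-\infty,0)$. Hence
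\[
\frac{\omega_n'}{\omega_n}=\frac2x+\sum_j\frac{(-1)^{j-1}}{x-y_j}+\frac{w'}w\in\Big[\frac1x,\frac3x\Big],\qquad x>0,
\]
and so $\omega_n(x)\le\max\{1,(x/\xi)^3\}$. In the same way $|\Im\log\omega_n|\le3\pi$ in $\C\setminus(-\infty,0]$. Therefore $\omega_n(z)\to1$ as $z\to\xi$, uniformly in $n$.

\emph{Step 2: the scale.}
For $s>0$ consider the functions $u(z)/T_n(\xi+sz)$, where $u$ is a complex polynomial of degree less than $N$. We regard them as a subspace $H_n$ of $L^2(\tau_n)$, where
\[
d\tau_n(x)=\omega_n(\xi+sx)\,d\sigma_1(\xi+sx)/h(s).
\]
Its reproducing kernel is $L_n(z,\overline{z'})$, where
\[
L_n(z,z')=g_n(z)g_n(z')\,k_n(\xi+sz,\xi+sz'),\qquad g_n(z)=\frac{(h(s)W_n(\xi))^{1/2}\,T_n(\xi)}{T_n(\xi+sz)}.
\]

For fixed $n$ we have $L_n(i,-i)\to0$ as $s\to0$. For fixed $s$ we claim that $L_n(i,-i)\to\infty$ as $n\to\infty$. By a theorem of M.~Riesz, the polynomials are dense in $L^2((1+x^2)\sigma_1)$. An indeterminate measure with this property has no finite accumulation point in its support (see \cite{Akh}), while $\xi$ is such a point. So $(1+x^2)\sigma_1$ is determinate, and by the same argument so is $(1+x^2)^2\sigma_1$. The Christoffel--Darboux kernels of the latter therefore tend to infinity at $(z,\bar z)$ for non-real $z$. The claim follows, because $H_n$ contains all polynomials of degree less than $N/2-1$ and $\omega_n\le C(1+x^2)^2$.

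We may thus choose $s=s_n\to0$ with $L_n(i,-i)=1$. By \eqref{local}, $\tau_n\to\nu$ vaguely. Also, $\sigma_1$ is doubling on intervals centered at $\xi$, so $\tau_n([-R,R])\le CR^\kappa$ for $R\ge1$, with $C$ and $\kappa$ independent of $n$.

\emph{Step 3: compactness.}
Let $f\in H_n$ and $z\in\C_+\setminus\{i\}$. Since $1\in H_n$, the function $x\mapsto(x-i)(f(x)-f(z))/(x-z)$ belongs to $H_n$, and it vanishes at $i$. Therefore
\begin{equation}\label{fPhi}
f(z)\Phi_n(z)=\int\frac{x-i}{x-z}\,f(x)L_n(x,i)\,d\tau_n(x),
\end{equation}
where $\Phi_n(z)$ denotes the right side for $f=1$. For $\|f\|=1$ this gives
\begin{equation}\label{fbound}
|f(z)\Phi_n(z)|\le1+|z-i|/\Im z .
\end{equation}
Fix an integer $d>\kappa+1$. Expanding $(x-i)/(x-z)$ in powers of $(z-i)/(x-i)$, we obtain
\[
\Phi_n(z)=\sum_{j<d}a_{j,n}(z-i)^j+(z-i)^d\,\mathcal C[\eta_n](z),\qquad\eta_n=(x-i)^{1-d}L_n(x,i)\,\tau_n .
\]
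Here $a_{0,n}=1$, and the total variations of the $\eta_n$ are bounded. Put $\Phi_n^*=\Phi_n/\max_j|a_{j,n}|$, so that $|\Phi_n^*|\le|\Phi_n|$. Along a subsequence, $\Phi_n^*\to\Phi^*\not\equiv0$ in $\C_+$, and $\Phi^*$ is of bounded type.

Pass to the variable $\zeta=(z-i)/(z+i)$. By Smirnov's theorem on Cauchy integrals, the means of $\log^+|\Phi_n^*|$ over the circles $|\zeta|=r<1$ are uniformly bounded. The means of $\log|\Phi_n^*|$ increase with $r$, and $\log|\Phi_n^*|\to\log|\Phi^*|$ in $L^1_{\rm loc}$. Hence $\log^-|\Phi_n^*|$ has uniformly bounded area integrals over each bounded subset of $\C_+$.

By \eqref{fbound} and symmetry, $\log^+|f|$ has uniformly bounded area integrals over each disk in $\C$, for all real $f\in H_n$ of norm one. The poles of $f$ lie at distance at least $\xi/s_n$ from the origin. By subharmonicity these $f$, and hence the kernels $L_n$, are locally uniformly bounded.

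\emph{Step 4.} Let $S$ be a limit of $L_n$ along a subsequence. Apply \eqref{fPhi} to $f=L_n(\cdot,t)$ and pass to the limit. We find that $S(z,t)\Phi^*(z)=c+(z-i)\,\mathcal C[\eta](z)$ for a constant $c$ and a finite complex measure $\eta$. So $S(\cdot,t)$ is of bounded type, and Lemma~\ref{lem:ident} gives $S=S_\nu^a$. Since $S(i,-i)=1$, we have $a>0$. It remains to replace $s_n$ by $s_n/a$ and to use $\omega_n(z_n)\to1$.
\end{proof}

\subsection{Varying weights}

\begin{proposition}\label{prop:varying}
Under the hypotheses of Theorem~\ref{thm:varying}, $\lambda$ has a continuous density. For $t$ in the interior of $J$ and $x_n=t+x/N$, $y_n=t+y/N$,
\[
\frac1N\big(\mu_n'(x_n)\mu_n'(y_n)\big)^{1/2}k_n(x_n,y_n)\to\frac{\sin\pi\lambda'(t)(x-y)}{\pi(x-y)}
\]
locally uniformly on $\R^2$.
\end{proposition}

\begin{proof}
On $J$ we have $\mu_n'=v_ne^{-NU_n}$ with $U_n=V_n-N^{-1}\log W_n$. The polynomial $Q_n$ has at most $N$ zeros, all negative, and $|\arg w|<\pi$ off $(-\infty,0]$. So the $U_n'$ are bounded in $C^\alpha(J)$. All estimates below are uniform for $t$ in a compact subset $J_0$ of the interior of $J$.

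\emph{Step 1: every limit is a sine kernel.}
Let $u$ be a polynomial of degree less than $N$, and let $z$ be close to $J_0$. Let $\mathfrak g$ be the Green function of $\overline\C\setminus J$ with pole at infinity, and let $\varpi_z$ be the harmonic measure. Then $\log|u(z)|\le N\mathfrak g(z)+\int\log|u|\,d\varpi_z$. We have $\mathfrak g(z)\le C|\Im z|$ and, because $U_n$ is bounded in $C^{1,\alpha}$ up to a constant, $|\int U_n\,d\varpi_z-U_n(\Re z)|\le C|\Im z|$.

With $\delta(x)=\operatorname{dist}(x,\partial J)^{1/2}$, the density of $\varpi_z$ is at most $C/(\delta(x)|\Im z|)$, and $\int|\log\delta|\,d\varpi_z\le C$. Jensen's inequality for $|u|^2e^{-NU_n}\delta$ now gives
\[
|u(z)|^2\le\frac C{|\Im z|}\,e^{NU_n(\Re z)+CN|\Im z|}\int|u|^2\,d\mu_n .
\]
Put $g_n(z)=(\mu_n'(t)/N)^{1/2}e^{-U_n'(t)z/2}$. Then $\mu_n'(x_n)/(Ng_n(x)^2)\to1$ locally uniformly. The factor $1/|\Im z|$ is removed by subharmonicity, since its logarithm is locally integrable. So on each compact set, for large $n$,
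\[
|g_n(z)|^2\,k_n(t+z/N,t+\bar z/N)\le Ce^{C|\Im z|},
\]
with $C$ independent of the set.

In particular, the probability measure $d\varrho_n=N^{-1}k_n(x,x)\,d\mu_n$ has a density which is bounded locally in the interior of $J$, uniformly in $n$. Every limit of the rescaled kernels is of exponential type and bounded on $\R$, hence of bounded type. By Lemma~\ref{lem:ident} it equals $\sin\pi a(x-y)/(\pi(x-y))$ for some $a\ge0$.

\emph{Step 2: the density does not depend on the scale.}
Put $m_n=\mathcal C[\varrho_n]$. We claim that, for fixed $L\ge1$ and small $\eta>0$,
\begin{equation}\label{locallaw}
\limsup_{n\to\infty}\big|\Im m_n(t+iL/N)-\Im m_n(t+i\eta)\big|\le C(\eta^{\alpha/2}+L^{-1/2}).
\end{equation}
Replacing $v_n$ by a fixed smooth function within a factor $1\pm\varepsilon$ changes $\varrho_n$ by a factor $1+O(\varepsilon)$. A smooth factor can be absorbed into $U_n$ without affecting the constants for large $n$. So it suffices to treat $v_n=1$.

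We use the loop equation, as in \cite{PS}. For $\phi\in C^1$ supported in the interior of $J$ write $\phi[x,y]=(\phi(x)-\phi(y))/(x-y)$. Integration by parts in the orthogonal polynomial ensemble of $\mu_n$ gives
\begin{multline*}
\iint\phi[x,y]\,d\varrho_n\,d\varrho_n-\int\phi\,U_n'\,d\varrho_n\\
=\frac1{N^2}\iint\phi[x,y]\,k_n(x,y)^2\,d\mu_n\,d\mu_n-\frac1N\int\phi'\,d\varrho_n .
\end{multline*}
Take $\phi(x)=\chi(x)/(x-z)$, where $\chi$ is a smooth cutoff equal to $1$ near $J_0$, and $z=t+i\eta$ with $1/N\le\eta\le1$. Then
\[
\phi[x,y]=-\frac{\chi(x)}{(x-z)(y-z)}+\frac{\chi[x,y]}{y-z}=O\Big(\frac1{|x-z|^2}+\frac1{|y-z|^2}\Big).
\]
By the reproducing property, the right side of the loop equation is $O(1/(N\eta))$. Hence
\[
m_n(z)^2-\mathcal C[(1-\chi)\varrho_n](z)\,m_n(z)+\mathcal C[b_n\varrho_n](z)=O\big(1/(N\eta)\big),
\]
where $b_n(y)=\chi(y)U_n'(y)-\int\chi[x,y]\,d\varrho_n(x)$ is real and bounded in $C^\alpha(\R)$.

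Write $b_n=b_n(t)+(b_n-b_n(t))$. The transforms of $(1-\chi)\varrho_n$ and $(b_n-b_n(t))\varrho_n$ at $z$ are within $O(\eta^\alpha)$ of their values at $t$, which are real and bounded. So $m_n(z)$ is bounded, and
\[
(m_n(z)+c_n)^2=d_n+O\big(\eta^\alpha+1/(N\eta)\big),
\]
with real $c_n,d_n$ independent of $\eta$. Since $\Im m_n>0$, it follows that
\[
\Im m_n(z)=\max\{-d_n,0\}^{1/2}+O\big((\eta^\alpha+1/(N\eta))^{1/2}\big).
\]
This proves \eqref{locallaw}.

\emph{Step 3.} Let $\mathsf J$ be the compression of multiplication by $x$ to the polynomials of degree less than $N$. Its eigenvalues are the zeros of $P_n$. The operator $(\mathsf J-z)^{-1}$ and the compression of $(x-z)^{-1}$ agree on polynomials vanishing at $z$. Their difference thus has rank at most one, and trace at most $2/\eta$ in modulus. So, for fixed $\eta$,
\[
\Im m_n(t+i\eta)=\Im\mathcal C[\chi\lambda](t+i\eta)+O(\eta)+o(1).
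\]
Along a subsequence as in Step 1, dominated convergence gives $\Im m_n(t+iL/N)\to\pi a$. Letting $L\to\infty$ in \eqref{locallaw}, we obtain
\[
|\pi a-\Im\mathcal C[\chi\lambda](t+i\eta)|\le C\eta^{\alpha/2}.
\]
Thus the Poisson integral of $\chi\lambda$ converges uniformly on $J_0$ as $\eta\to0$. Hence $\lambda$ has a continuous density, and $a=\lambda'(t)$ for every subsequence.
\end{proof}

\section{Asymptotics}\label{sec:asym}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:char}(ii), we may replace the $n$-th system by a separated one, so close to it that neither the hypothesis nor the conclusion changes. We then have a model. Move the origin slightly to the left, into the gap between $I$ and $[0,\infty)$. This keeps $r_n/\xi_n\to0$ and makes all negative moments of $\mu_n$ finite. Write $\|\cdot\|=\|\cdot\|_{\xi_n}$, and let $x,y$ range over a fixed compact set.

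By \eqref{mixture},
\[
g_n(x)g_n(y)\frac{K_n(x_n,y_n)}{W_n(y_n)}=\E\,Y(x,y),\qquad Y(x,y)=g_n(x)g_n(y)\,k^q(x_n,y_n)\,e^{-F(y_n)} .
\]
We have $\sigma/q=e^{-F}\mu_n$. Apply Lemma~\ref{lem:stable} to $f_n=F(\xi_n)-F$, for an arbitrary choice of realizations with $\|F\|\le M$. It shows that, for every fixed $M$,
\begin{equation}\label{good}
\sup_{\|F\|\le M}|Y(x,y)-S(x,y)|\to0 ,
\end{equation}
uniformly in $x,y$. By Proposition~\ref{prop:tight}, $\PP(\|F\|>M)\le C/M^2$. It remains to show that this event contributes little to $\E Y$.

Put $\kappa_x=Y(x,x)\ge0$. By \eqref{good} there is $C_0$, independent of $M$, such that $\kappa_x\le C_0$ on $\{\|F\|\le M\}$ for $n\ge n(M)$. For $c\in[0,1]$ form a new model by adding to $\sigma$ the mass $c\,g_n(x)^2Q_n(x_n)$ at $x_n$. This multiplies $D_N(\sigma/q)$ by $1+c\kappa_x$. By \eqref{law}, the new law of $q$ is
\[
d\widetilde\PP=\frac{1+c\kappa_x}{\E(1+c\kappa_x)}\,d\PP .
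\]
Let $\widetilde Q$ and $\widetilde F=\log(q/\widetilde Q)$ belong to the new model. The difference $F-\widetilde F$ is not random, and Section~\ref{sec:fluct} applies to $\widetilde F$ with the same constants.

Fix $\delta\in(0,1/2]$ and put $\delta'=\delta/(C_0+2)$. By Proposition~\ref{prop:tight} there are $M_0,M_1$, independent of $n$, $x$ and $c$, such that
\[
\PP(\|F\|\le M_0)\ge1/2,\qquad\widetilde\PP(\|\widetilde F\|>M_1)<\delta' .
\]
We claim that, for $M\ge M_0+2M_1$ and $n\ge n(M)$,
\begin{equation}\label{UI}
\E\big[\kappa_x;\ \|F\|>M\big]\le\delta .
\end{equation}
If not, choose $c$ with $c\,\E[\kappa_x;\|F\|>M]=\delta$. Then $\E(1+c\kappa_x)\le C_0+2$. So both events $\{\|F\|>M\}$ and $\{\|F\|\le M_0\}$ have $\widetilde\PP$-probability at least $\delta'$, and both meet $\{\|\widetilde F\|\le M_1\}$. The second intersection gives $\|F-\widetilde F\|\le M_0+M_1$. The first then gives $M<M_0+2M_1$, a contradiction.

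Now fix $\delta=1/2$ and take $c=1$, with the mass placed at $y_n$. By \eqref{UI}, $\E(1+\kappa_y)\le C_0+2$ for large $n$. As above, $\|F-\widetilde F\|$ is then bounded. Applying \eqref{expmoment} to $\widetilde F$, we get
\[
\E\big[\kappa_y\,e^{F(x_n)-F(y_n)}\big]\le(C_0+2)\,\widetilde\E\,e^{F(x_n)-F(y_n)}\le C_1
\]
for large $n$, with a constant $C_1$.

Since $k^q$ is positive semidefinite, $|Y(x,y)|^2\le\kappa_x\kappa_y\,e^{F(x_n)-F(y_n)}$. For any $\delta$, the Cauchy--Schwarz inequality and \eqref{UI} give
\[
\E\big[|Y(x,y)|;\ \|F\|>M\big]\le(C_1\delta)^{1/2}
\]
for large $M$ and $n$. Together with \eqref{good}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
It suffices to argue along a subsequence as in Proposition~\ref{prop:fixed}. Theorem~\ref{thm:main} applies with the scale $s_n$ and with $g_n(x)=(h(s_n)W_n(\xi+s_nx))^{1/2}$ on compact sets. It gives
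\[
h(s_n)\,\widehat K_n(\xi+s_nx,\xi+s_ny)\to S_\nu(x,y).
\]
At $x=y=0$ this says that $h(s_n)/h(r_n)\to1$. As $h$ is increasing and regularly varying with positive index, $s_n/r_n\to1$. This proves (i).

For (ii) we use the argument of Freud and Levin \cite{LL}. By Proposition~\ref{prop:fixed} and Hurwitz's theorem, $k_n(\cdot,\xi)$ has a zero at $\xi+r_n(1+o(1))$. The zeros of $(x-\xi)k_n(x,\xi)$ interlace or coincide with those of $P_n$, because $P_n$ is the orthogonal polynomial of $\mu_n$. So $P_n$ has a zero $\zeta_n=\xi+O(r_n)$. Its other zeros are exactly those of $k_n(\cdot,\zeta_n)$. By Hurwitz's theorem again, those within $O(r_n)$ of $\xi$ are $\zeta_n+r_n(j+o(1))$, $j\in\Z\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varying}]
By Proposition~\ref{prop:varying}, the hypotheses of Theorem~\ref{thm:main} hold with $\xi_n=t$, $r_n=1/(N\lambda'(t))$ and $g_n(x)=(r_n\mu_n'(x_n))^{1/2}$ on compact sets. Here $\nu$ is Lebesgue measure and $S$ is the sine kernel. Since $\mu_n'=W_n\sigma_{1,n}'$, the conclusion of Theorem~\ref{thm:main} is the required limit.
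\end{proof}

\end{document}
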